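\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ii}{\mathbf i}
\newcommand{\nn}{\mathfrak n}
\newcommand{\lo}{\mathfrak l}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\Es}{\operatorname{Es}}

\title[Long-range loop-erased walk at the short-range threshold]{The growth exponent of long-range loop-erased random walk at the short-range threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

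\begin{document}

\begin{abstract}
We consider the loop-erasure of a random walk on $\Z^2$ or $\Z^3$ whose step distribution decays like $|x|^{-d-\alpha}$. We prove that, as $\alpha\uparrow2$, its upper and lower growth exponents converge at a polynomial rate to the exponent of the nearest-neighbour model. In the plane the limit is $5/4$. The main tool is an exact formula for the first variation of connection probabilities in weighted spanning forests.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The loop-erased random walk, introduced by Lawler in \cite{La1}, is one of the few non-Gaussian critical models that can be analysed in both two and three dimensions. Let $M_n$ be the number of steps that remain when loops are chronologically erased from a walk on $\Z^d$, started at the origin and stopped upon leaving the ball of radius $n$. For the simple random walk one has $\EE M_n=n^{\beta_d+o(1)}$, and $\beta_d$ is called the growth exponent. The value $\beta_2=5/4$ was established by Kenyon in \cite{Ke}, and Masson \cite{Ma} extended it to symmetric walks with bounded steps. The existence of $\beta_3\in(1,5/3]$ is due to Shiraishi \cite{Sh}. For estimates up to constants, see \cite{La3} and \cite{LS}.

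In this paper we study walks with heavy tails. We take $d\in\{2,3\}$, $0<\alpha<2$, and a step distribution $p$ such that
\begin{equation}\label{hyp}
p(x)=p(-x)>0\quad\text{for } x\ne0,\qquad \lim_{|x|\to\infty}|x|^{d+\alpha}p(x)\in(0,\infty).
\end{equation}
This includes the following cases:
\begin{itemize}
\item[(i)] $p(x)$ is proportional to $|x|^{-d-\alpha}$;
\item[(ii)] $p$ is the jump distribution of $(-\Delta)^{\alpha/2}$, where $\Delta$ is the lattice Laplacian;
\item[(iii)] $p$ is the rounded isotropic power law simulated in \cite{XPFD}.
\end{itemize}
The lower and upper growth exponents of $p$ are
\[
\beta^-(p)=\liminf_{n\to\infty}\frac{\log \EE M_n}{\log n},\qquad
\beta^+(p)=\limsup_{n\to\infty}\frac{\log \EE M_n}{\log n}.
\]

How long-range critical exponents turn into short-range ones is a question that goes back to Fisher, Ma and Nickel \cite{FMN} and to Sak \cite{Sa}, who predicted that they match continuously at a threshold value of $\alpha$. See \cite{Hu} for a recent account in the case of percolation. The loop-erased walk corresponds to the $O(n)$ model at $n=-2$, see \cite{WF}, and the predicted threshold is $\alpha=2$. Xiao, Pan, Fan and Deng \cite{XPFD} found in extensive simulations that the growth exponent is a nontrivial function of $\alpha\in(d/2,2)$, and that it approaches $\beta_d$ as $\alpha\uparrow2$. Our purpose is to prove the latter prediction. The difficulty lies in the order of the limits: the exponent is computed at fixed $\alpha<2$, where the walk converges to a pure jump process.

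We work with the spanning forest generated by Wilson's algorithm on a network with killing (see Section \ref{pl} for the definitions). Let $\gamma_a$ be the branch from a vertex $a$ to its root, and write $a\con b$ if $\gamma_a$ and $\gamma_b$ meet. On this event let $x$ be their first common vertex. Start an independent walk at $x$, and let $w$ be the last vertex of $\gamma_a\cup\gamma_b$ that it visits before being killed. Finally, put
\begin{equation}\label{wa}
w_a=\begin{cases}w,& w\in\gamma_b,\\ x,& w\notin\gamma_b,\end{cases}
\qquad\qquad
w_b=\begin{cases}w,& w\in\gamma_a,\\ x,& w\notin\gamma_a.\end{cases}
\end{equation}
Our analysis rests on the following identity.

\begin{theorem}\label{var}
Let $Q_t$ be a continuously differentiable family of networks on a finite set, with positive Green functions $G_t$, and let $\ell=\p_t\log G_t$. Then, for all vertices $a,b$,
\begin{equation}\label{varf}
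\frac{d}{dt}\,\PP_t(a\con b)=\EE_t\big[\ell(a,w_a)+\ell(b,w_b)-2\ell(x,w)\,;\ a\con b\big].
\end{equation}
\end{theorem}

The perturbation enters \eqref{varf} only through the relative change of the Green function. This is what makes the formula useful here. The conductances of $(-\Delta)^s$ and $-\Delta$ are not comparable, whereas their Green functions are nearly proportional over a long range of scales when $s$ is close to $1$. We use Theorem \ref{var} to transfer the nearest-neighbour exponent to every such range, and we then join consecutive ranges by multiplicative inequalities. This leads to our main result.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$. There exist $C,\theta>0$, depending only on $d$, such that for every $0<\alpha<2$ and every $p$ satisfying \eqref{hyp},
\[
\beta_d-C(2-\alpha)^\theta\ \le\ \beta^-(p)\ \le\ \beta^+(p)\ \le\ \beta_d+C(2-\alpha)^\theta .
\]
\end{theorem}

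In the plane, Theorem \ref{main} has the following explicit consequence.

\begin{theorem}\label{plane}
For each $0<\alpha<2$ let $p_\alpha$ be a step distribution on $\Z^2$ satisfying \eqref{hyp}. Then,
\[
\lim_{\alpha\uparrow2}\beta^-(p_\alpha)=\lim_{\alpha\uparrow2}\beta^+(p_\alpha)=\frac54 .
\]
\end{theorem}

Rigorous bounds on the long-range exponents were recently derived by Cai \cite{Ca} from an inequality for spanning trees. To our knowledge, no relation between $\beta^\pm(p)$ and $\beta_d$ had been proved. We do not address the equality of $\beta^-(p)$ and $\beta^+(p)$ at fixed $\alpha$, nor the range $\alpha\ge2$. Concerning the methods, the idea of comparing loop-erased walks by interpolating between networks is due to Kozma \cite{Ko}, who modifies the network one box at a time. Obtaining the exponent from an estimate at a fixed ratio of scales and from multiplicative inequalities is the strategy of \cite{Ma}. Here, long jumps take the place of the separation lemma used in that paper. The cancellation behind Theorem \ref{var} is related to Fomin's identity \cite{Fo}.

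The paper is arranged as follows. Section \ref{pl} contains the facts on spanning forests and on fractional powers of the lattice Laplacian that we need. In Section \ref{sv} we prove Theorem \ref{var}, and in Section \ref{sm} the multiplicative inequalities. In Section \ref{sf} we compare $(-\Delta)^s$ with $-\Delta$. In Section \ref{final} we pass to general step distributions and prove Theorem \ref{main}.

\section{Preliminaries}\label{pl}

Throughout, $d\in\{2,3\}$ and $\xi=2-\beta_d\in(0,1)$. We write $B(x,r)$ for the closed Euclidean ball in $\Z^d$, $B(r)=B(0,r)$, $\br x=1+|x|$ and $\ii=(1,0,\dots,0)$. The letter $C$ denotes constants depending only on $d$. Paths are self-avoiding, and may consist of one vertex.

A \emph{network} on a set $V$ is a symmetric matrix $Q$ with conductances $c(x,y)=-Q(x,y)\ge0$, $x\ne y$, and killing rates $\kappa(x)=\sum_yQ(x,y)\ge0$. We assume either that $V$ is finite and $Q$ is positive definite, or that $V=\Z^d$, $Q$ is translation invariant and $\kappa>0$. The walk with generator $-Q$ reaches a cemetery $\p$ after finitely many steps, and its Green function is $G=Q^{-1}$. We set $c(x,\p)=\kappa(x)$. Sums over the destination of a jump include $\p$.

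For a finite set $A$, let $H_A(x,w)$ be the probability that the walk from $x$ first visits $A$ at $w$, and $h_A(x)$ the probability that it never visits $A$. Thus $h_A(\p)=1$. The equilibrium measure of $A$ is $q_A(w)=\sum_yc(w,y)h_A(y)$, $w\in A$, and its mass is the capacity $\Cp(A)$. If $G^A$ is the Green function of the walk killed on $A$, then
\begin{gather}
1-h_A(x)=\sum_{w\in A}G(x,w)q_A(w),\qquad q_A(w)=\sum_{y}\kappa(y)H_A(y,w),\label{last}\\
G^A(x,y)=G(x,y)-\sum_{w\in A}H_A(x,w)G(w,y).\label{first}
\end{gather}
The term $G(x,w)q_A(w)$ is the probability that the last visit to $A$ occurs at $w$.

For a finite union $F$ of disjoint trees in $V$ we put
\[
\mu(F)=\det\big(G(x,y)\big)_{x,y\in F}\prod_{\{x,y\}\text{ edge of }F}c(x,y),
\]
and we define $\mu^A$ in the same way from $G^A$. If $F$ and $F'$ have no common vertex, then $\mu(F\cup F')=\mu(F)\mu^F(F')$. In particular, the determinant is a product of diagonal values of Green functions. Hence $\mu$ decreases when vertices are removed from $V$, or when entries of $Q$ are increased. If $\gamma$ is a path from $a$ to $u$ in $V\setminus A$ and $w\in A\cup\{\p\}$, then $\mu^A(\gamma)c(u,w)$ is the probability that the walk from $a$, stopped on $A\cup\{\p\}$, has loop-erasure $\gamma$ followed by $w$. The sum of $\mu^A(\gamma)$ over all paths from $a$ to $u$ is $G^A(a,u)$. For these facts see \cite[Chap.\ 9]{LL}.

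Wilson's algorithm \cite{Wi} rooted at $\p$ produces a random spanning tree of $V\cup\{\p\}$, whose law does not depend on the order in which the vertices are processed. Removing $\p$ we obtain the \emph{forest} of the network, and we let
\[
D(a,b)=1-\PP(a\con b),\qquad D(a,\p)=D(\p,a)=D(\p,\p)=1 .
\]
The function $D$ satisfies the triangle inequality. More generally, let $Z^A(y,z)$ be the probability that two independent walks from $y$ and $z$ avoid $A$, and that the second avoids the loop-erasure of the first. For $y,z\in V$ this is the sum of $\kappa(u)\kappa(v)\mu^A(\gamma\cup\eta)$ over all disjoint paths $\gamma,\eta$ from $y,z$, where $u,v$ are their endpoints. Therefore, $Z^A$ is symmetric, $Z^\varnothing=D$, and
\begin{equation}\label{Zb}
Z^A(y,z)\le\min\{h_A(y)h_A(z),\ D(y,z)\}.
\end{equation}
Let $P^{A,U}(y,\cdot)$ be the distribution of the first position outside $U$ (possibly $\p$) of the walk from $y$, restricted to the event that $A$ has not been visited up to that time. For $u\in A\cap U$ we set
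\begin{equation}\label{exit}
m^{A,U}(u,z)=\sum_yc(u,y)P^{A,U}(y,z),\qquad\text{so that}\qquad q_A(u)=\sum_zm^{A,U}(u,z)h_A(z).
\end{equation}

\begin{lemma}\label{stop}
One has $Z^A(y,z)\le\sum_{y',z'}P^{A,U}(y,y')P^{A,U'}(z,z')Z^A(y',z')$.
\end{lemma}

\begin{proof}
We require the second walk to avoid the loop-erasure of the first only from the time it leaves $U'$. This gives $Z^A(y,z)\le\sum_{z'}P^{A,U'}(z,z')Z^A(y,z')$. We then use the symmetry of $Z^A$ and repeat the argument.
\end{proof}

\begin{lemma}\label{dom}
Let $Q$, $Q'$ be networks on $V$ and on a finite set $V'\subset V$. Suppose that $c'\le c$ on $V'$, and that $Q'\ge Q$ as quadratic forms on functions supported in $V'$. Then, the probability that $a,b\in V'$ are not joined by a path inside $V'$ in the forest of $Q$ is at most $D'(a,b)$.
\end{lemma}

\begin{proof}
By the transfer current theorem \cite{BP}, the edges of the forest of $Q$ form a determinantal process with kernel $\sqrt c\,\nabla G\nabla^*\sqrt c$, where $\nabla$ is the incidence matrix. Determinantal processes with kernels $0\le K_1\le K_2\le I$ are stochastically ordered, see \cite{BBL}, \cite{Ly}. The hypothesis gives $G'\le G$ as forms on $V'$. On the edges inside $V'$, the forest of $Q$ thus dominates the process with kernel $\sqrt c\,\nabla G'\nabla^*\sqrt c$. Keeping each edge of the latter independently with probability $c'/c$ produces the edges of the forest of $Q'$.
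\end{proof}

If $-Q$ generates a symmetric walk on $\Z^d$ without killing, we denote by $Q_n$ the network obtained by restricting the matrix $Q$ to $B(n)$, and by $G_n,\mu_n,D_n$ the associated quantities. We keep track of the point where the walk leaves $B(n)$, and treat every such point as a copy of $\p$. By Lemma \ref{dom}, $D_n(a,b)$ is nonincreasing in $n$.

We next recall what is known in the nearest-neighbour case. Consider two independent simple random walks from the origin, stopped upon leaving $B(n)$. Let $\Es(n)$ be the probability that the second, after time zero, avoids the loop-erasure of the first. Let $\Es(m,n)$ be the probability that it avoids the part of that loop-erasure which follows the last visit to $B(m)$. Then,
\[
\Es(n)\asymp n^{-\xi},\qquad \Es(m,n)\asymp(m/n)^\xi,\qquad 1\le m\le n .
\]
For $d=3$ this is \cite[Cor.\ 1.3]{LS}. For $d=2$ it follows from \cite{La3} and \cite{Ma}; the results of \cite{Ma} are collected in \cite[Sec.\ 3.2]{BM}. By lattice symmetry $D_n(0,\ii)\ge\Es(n)$. If $4\le m=4|z|\le n$, the Harnack inequality in $B(m/2)$ gives $D_n(0,z)\le C\Es(m,n)+Cn^{1-d}$, where the last term accounts for the two walks having the same exit point. Hence, for the simple random walk,
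\begin{equation}\label{srw}
D_n(0,\ii)\ge C^{-1}n^{-\xi},\qquad D_n(0,z)\le C(|z|/n)^\xi .
\end{equation}

We shall approximate a walk in a ball by a translation invariant walk with killing. The next definition lists what is required of the approximation.

\begin{definition}\label{adm}
Let $7/8\le s\le1$ and $\alpha=2s$. Let $-Q$ generate a symmetric walk on $\Z^d$ with jump rates $c(x)$. A family of translation invariant networks $Q^R$, $R\ge r_0\ge1$, is \emph{admissible} for $Q$ if the following hold for all $r,R\ge r_0$.
\begin{itemize}
\item[(a)] The killing rate of $Q^R$ satisfies $R^{-\alpha}\le\kappa\le2R^{-\alpha}$. The matrix $Q^R-Q$ is positive semidefinite and has nonnegative entries.
\item[(b)] One has $c(x)\ge C^{-1}(1-s)|x|^{-d-\alpha}$ for $|x|\ge r_0$, and $c(x)\le C(1-s)|x|^{-d-\alpha}$ for $|x|\ge2r_0$. Moreover, $\sum_{|x|\le r}c(x)|x|^2\le Cr^{2-\alpha}$.
\item[(c)] The walk of $Q^R$ from $0$ visits $\Z^d\setminus B(uR)$ with probability at most $6e^{-u/4}$, $u>0$.
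\item[(d)] The Green function of $Q^R$ satisfies $\sum_{y\in B(r)}G(x,y)\le Cr^\alpha\log(2+R/r)$ for all $x$.
\item[(e)] For $Q^R$ one has $h_{B(r)}(z)\ge(C\log(2+R/r))^{-1}$ if $r\le R$ and $|z|>Mr$.
\end{itemize}
Here $C$ and $M\ge d$ depend only on $d$, whereas $r_0$ may depend on $Q$.
\end{definition}

By (a), the walk of $Q^R$ is the walk of $Q$ killed at a random time. We record four further consequences. First, let $\vf_r=\vf(\cdot/r)$, where $0\le\vf\le1$ is smooth, equals $1$ on the unit ball and vanishes outside its double. Using (b) and symmetric second differences, we find
\begin{equation}\label{cut}
|Q\vf_r(z)|+|(Q^R-\kappa)\vf_r(z)|\le Cr^d(r+|z|)^{-d-\alpha}.
\end{equation}
Second, for $Q^R$ this gives $\Cp(B(10R))\le(\vf_{10R},Q^R\vf_{10R})\le CR^{d-\alpha}$. By (c) and the Markov property, the range of the walk is covered by at most two balls of radius $10R$ on average. Thus,
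\begin{equation}\label{cap}
\EE\Cp(\gamma_0)\le CR^{d-\alpha}.
\end{equation}
Third, for the network $Q_n$ with $n\ge Mr$ we have
\begin{equation}\label{escn}
h_{B(r)}(z)\ge(C\log(2+n/r))^{-1},\qquad |z|>Mr .
\end{equation}
Indeed, take $R=C_1n^2/r$. By (a) and (d), the walk of $Q^R$ is killed inside $B(n)$ with probability at most $Cn/R$. For $C_1$ large this is less than half of the lower bound in (e).

Fourth, let $r_0\le\rho\le R$ and start the walk of $Q^R$ at $x\in B(v,\rho)$. Let $z_1$ be its first position outside $B(v,M\rho)$, possibly $\p$. If it returns to $B(v,\rho)$, let $z_2$ be its next position outside $B(v,M\rho)$, and so on. We call $\nn_x(z)=\EE\,\#\{k\mid z_k=z\}$ the \emph{crossing measure} of $B(v,\rho)$. By (e), its total mass satisfies
\begin{equation}\label{cross}
|\nn_x|\le C\log(2+R/\rho).
\end{equation}

Our basic example is
\begin{equation}\label{frac}
Q=(-\Delta)^s,\qquad Q^R=(R^{-2}-\Delta)^s,\qquad \Delta f(x)=\sum_{|y-x|=1}(f(y)-f(x)).
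\end{equation}
Let $k_t(x)$ be the kernel of $e^{t\Delta}$. By subordination, the conductances of $Q^R$ (for $s<1$) and its Green function are
\begin{equation}\label{sub}
c^R_s(x)=\frac{s}{\Gamma(1-s)}\int_0^\infty e^{-t/R^2}k_t(x)\frac{dt}{t^{1+s}},\qquad
G(x)=\frac1{\Gamma(s)}\int_0^\infty e^{-t/R^2}k_t(x)\frac{dt}{t^{1-s}} .
\end{equation}
The jump rates $c_s$ of $Q$ correspond to $R=\infty$. We use the standard bounds
\begin{equation}\label{hk}
\begin{aligned}
&k_t(x)\le Ct^{-d/2}e^{-|x|/\sqrt t}\quad(t\ge1),\qquad k_t(x)\le Ct^{\min\{|x|_1,3\}}e^{-|x|}\quad(t\le1),\\
&k_t(x)\ge C^{-1}t^{-d/2}e^{-C|x|^2/t}\quad(t\ge\br x).
\end{aligned}
\end{equation}
Furthermore, $k_t(x)=\prod_if(x_i)$, where $f(j)=e^{-2t}I_j(2t)$ is even and log-concave, and satisfies the Bessel recurrence $f(j-1)-f(j+1)=jf(j)/t$. It follows that
\begin{equation}\label{hk2}
k_t(y)\ge k_t(z)\ \text{ if }|y|_1\le|z|_\infty,\qquad
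|k_t(y)-k_t(x)|\le\frac{\br x}{t}\,k_t(x)\ \text{ if }|x-y|=1 .
\end{equation}

\begin{proposition}\label{fracadm}
The family \eqref{frac} is admissible with $r_0=1$.
\end{proposition}

\begin{proof}
We have $\kappa=R^{-\alpha}$, and (a) follows from the spectral theorem and from subordination. Since $s/\Gamma(1-s)\asymp1-s$, the pointwise bounds in (b) follow from \eqref{hk}. They imply the last one, because $c_s\le C$ and $(1-s)\sum_{0<|x|\le r}|x|^{2-d-\alpha}\le Cr^{2-\alpha}$. For $g(x)=\cosh(x_i/2R)$ we have
\begin{equation}\label{cosh}
Q^Rg=\big(R^{-2}-2(\cosh(1/2R)-1)\big)^sg\ge\tfrac23R^{-\alpha}g .
\end{equation}
Thus $g$ is superharmonic, and (c) follows by optional stopping. To obtain (d), insert $\sum_{y\in B(r)}k_t(x-y)\le\min\{1,Cr^dt^{-d/2}\}$ in \eqref{sub}. Finally, let $|y|\le r\le R$ and $|z|>Mr$. By \eqref{hk2}, $k_t(y)-k_t(z)\ge0$ for all $t$. By \eqref{hk}, this difference is at least $C^{-1}r^{-d}$ for $4r^2\le t\le8r^2$, if $M$ is large. Hence,
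\begin{equation}\label{gap}
G(y)-G(z)\ge C^{-1}r^{\alpha-d}.
\end{equation}
Since $G$ is superharmonic, $h_{B(r)}(z)\ge1-G(z)/\min_{B(r)}G$. The minimum is at most $Cr^{\alpha-d}\log(2+R/r)$ by (d), and (e) follows.
\end{proof}

We close the section with an estimate of $\p_s\log G$. We let $\lo(x)=\log(2+R/\br x+|x|/R)$.

\begin{lemma}\label{logG}
There exists $R_0=R_0(d)$ such that, for $R\ge R_0$, the Green function in \eqref{sub} satisfies $\p_s\log G(x)=\la(x)+\log R^2-\Gamma'(s)/\Gamma(s)$, where
\[
|\la(x)|\le C\lo(x),\qquad |\la(x)-\la(y)|\le C\lo(x)\frac{(1+|x|/R)^2}{\br x}\quad\text{if }|x-y|=1 .
\]
\end{lemma}

\begin{proof}
Let $[\,\cdot\,]_x$ denote the average with respect to the measure $t^{s-1}e^{-t/R^2}k_t(x)dt$. Then $\la(x)=[\log(t/R^2)]_x$. Put $K=1+|x|/R$. Integrating over $[T,2T]$ with $T=\br x\min\{\br x,R\}$, we obtain from \eqref{hk}
\begin{equation}\label{Glow}
G(x)\ge C^{-1}\br x^{\alpha-d}e^{-CK}.
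\end{equation}
The range $t\ge C_1KR^2$ contributes at most $CR^{2+\alpha-d}e^{-C_1K}$ to $G(x)[t]_x$. If $|x|_1\ge3$, the ranges $t\le1$ and $1\le t\le(|x|/C_1K)^2$ contribute at most $Ce^{-|x|}$ and $C|x|^{\alpha-d-4}e^{-C_1K/2}$ to $G(x)[t^{-2}]_x$. Choosing $C_1$ and $R_0$ large, we conclude that
\[
[t]_x\le CKR^2,\qquad [t^{-2}]_x\le CK^4\br x^{-4}\quad\text{if }|x|_1\ge3 .
\]
For $|x|_1\le2$ we have $[t^{-1/2}]_x\le C$. By Jensen's inequality, $[\log^2(t/R^2)]_x\le C\lo(x)^2$ for all $x$. This gives the first bound, and also the second one near the origin. Elsewhere we may assume $G(x)\le G(y)$, and we write
\[
\la(y)-\la(x)=\frac{G(x)}{G(y)}\Big[\big(\log(t/R^2)-\la(x)\big)\Big(\frac{k_t(y)}{k_t(x)}-1\Big)\Big]_x .
\]
The claim follows from \eqref{hk2} and the Cauchy--Schwarz inequality.
\end{proof}

\section{First variation of the connection probability}\label{sv}

A dot denotes differentiation in $t$. We write $S=\gamma_a\cup\gamma_b$, and we denote by $\nu=\nu_{a,b}$ the joint law of $(\gamma_a,\gamma_b,x,w)$ restricted to $\{a\con b\}$. Thus, given the branches, $w$ has distribution $G(x,\cdot)q_S(\cdot)$. We shall prove that
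\begin{equation}\label{var2}
\frac{d}{dt}\PP(a\con b)=\EE\sum_v\big(q_{\gamma_b}(v)\dot G(a,v)+q_{\gamma_a}(v)\dot G(b,v)\big)
-2\,\EE\Big[\sum_vq_S(v)\dot G(x,v)\,;\,a\con b\Big],
\end{equation}
and that
\begin{equation}\label{marg}
\nu(w_a=v)=G(a,v)\,\EE q_{\gamma_b}(v),\qquad \nu(w_b=v)=G(b,v)\,\EE q_{\gamma_a}(v).
\end{equation}
Together, these two formulas give \eqref{varf}.

\begin{proof}[Proof of Theorem \ref{var}]
Fix vertices $a,a',b,b'$, not necessarily distinct. Let $W(aa'|bb')$ be the sum of $\mu(\gamma\cup\eta)$ over disjoint paths joining $a$ to $a'$ and $b$ to $b'$, and use the same notation for three paths. A tree is \emph{spanned} by some of its vertices if it is the union of the paths between them. Three vertices of a tree have a \emph{median}, the unique vertex lying on all three of these paths. Let $Y(abb';v)$ be the total $\mu$-weight of the trees spanned by $a,b,b'$ with median $v$. We write $Y(abb';v|yz)$ for the total weight of the disjoint unions of such a tree and a path joining $y$ to $z$.

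For $v\in F$, the quantity $\mu(F)H_F(y,v)$ is the total weight of the ways of attaching $y$ to $F$ at $v$ by a path. Consequently, \eqref{first} gives
\begin{equation}\label{U}
U\overset{def}{=}G(a,a')G(b,b')-W(aa'|bb')=\sum_vY(abb';v)G(v,a')=\sum_vY(aba';v)G(v,b').
\end{equation}
Since $\sum_{y}G(\cdot,y)\kappa(y)=1$, we have $\PP(a\con b)=\sum_{a',b'}\kappa(a')\kappa(b')U$.

We now differentiate $W(aa'|bb')$. Differentiating the conductance of an edge $\{y,z\}$ cuts one of the paths in two and produces the factor $-\dot Q(y,z)$. The determinant in $\mu(F)$ equals $\det Q|_{V\setminus F}/\det Q$, so its logarithmic derivative is $-\sum_{y,z}\dot Q(y,z)(G-G^F)(y,z)$. Therefore,
\begin{equation}\label{Wdot}
\dot W(aa'|bb')=-\sum_{y,z}\dot Q(y,z)K(y,z),
\end{equation}
where
\[
K(y,z)=W(ay|za'|bb')+W(aa'|by|zb')+G(y,z)W(aa'|bb')-W(aa'|bb'|yz).
\]
Note that the first two terms vanish when $y=z$. In each term with three paths we sum over the path ending at $z$, and apply \eqref{first}. We find
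\begin{align*}
W(ay|za'|bb')&=G(a',z)W(ay|bb')-\sum_v\big(Y(aa'y;v|bb')+Y(a'bb';v|ay)\big)G(v,z),\\
W(aa'|by|zb')&=G(b',z)W(aa'|by)-\sum_v\big(Y(aa'b';v|by)+Y(bb'y;v|aa')\big)G(v,z),\\
W(aa'|bb'|yz)&=G(y,z)W(aa'|bb')-\sum_v\big(Y(aa'y;v|bb')+Y(bb'y;v|aa')\big)G(v,z).
\end{align*}
The terms in which $y$ is one of the three spanning vertices cancel, and we are left with
\begin{equation}\label{K}
K(y,z)=G(a',z)W(ay|bb')-\sum_vY(a'bb';v|ay)G(v,z)+\{(a,a')\rightleftarrows(b,b')\},
\end{equation}
where the braces stand for the same two terms with the pairs exchanged. Next we sum over the path ending at $y$. This gives
\begin{align*}
W(ay|bb')&=G(a,y)G(b,b')-\sum_uY(abb';u)G(u,y),\\
Y(a'bb';v|ay)&=Y(a'bb';v)G(a,y)-\sum_{F,u}\mu(F)H_F(a,u)G(u,y),
\end{align*}
where $F$ runs over the trees spanned by $a',b,b'$ with median $v$.

In a tree $\tau$ spanned by four vertices, consider the median of three of them and the point at which the fourth is attached to the tree that they span. This unordered pair $\{u_\tau,v_\tau\}$ does not depend on the choice of the fourth vertex: it consists of the two branch points of $\tau$, which may coincide with each other or with spanning vertices. Substituting in \eqref{K} and \eqref{Wdot}, and using $\dot G=-G\dot QG$, we thus obtain
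\begin{align}\label{Udot}
\dot U={}&\sum_v\big(Y(a'bb';v)\dot G(v,a)+Y(aa'b';v)\dot G(v,b)\big)-2\sum_\tau\mu(\tau)\dot G(u_\tau,v_\tau)\\
&+\sum_v\big(Y(abb';v)\dot G(v,a')+Y(aba';v)\dot G(v,b')\big),\notag
\end{align}
with $\tau$ ranging over the trees spanned by $a,a',b,b'$. When we differentiate $\sum\kappa(a')\kappa(b')U$, the second line of \eqref{Udot} cancels the terms containing $\dot\kappa$, by \eqref{U} and the identity $\dot G\kappa+G\dot\kappa=0$. By the second formula in \eqref{last},
\[
\sum_{a',b'}\kappa(a')\kappa(b')Y(a'bb';v)=\EE q_{\gamma_b}(v),
\]
and similarly with $a$ in place of $b$. Finally, by Wilson's algorithm, $\kappa(b')\mu(F)$ is the probability that $S$ is a given tree $F$ spanned by $a,b,b'$ and has root $b'$. Attaching $a'$ to $F$ at $v$ and summing against $\kappa(a')$ produces $q_F(v)$. This proves \eqref{var2}.

The same argument shows that $\nu$ is the image of the measure $\kappa(a')\kappa(b')\mu(\tau)G(u_\tau,v_\tau)$, where $S$ is spanned by $a,b,b'$ and $w$ is the point at which $a'$ is attached to $S$. By \eqref{wa}, $w_a$ is the median of $a',b,b'$. We fix the tree $F$ spanned by these three vertices, with median $v$, and sum over the ways of attaching $a$. The result is $\mu(F)\sum_uH_F(a,u)G(u,v)=\mu(F)G(a,v)$. This proves the first identity in \eqref{marg}, and the second is symmetric.
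\end{proof}

Formulas \eqref{var2}, \eqref{marg} and \eqref{varf} also hold for translation invariant networks on $\Z^d$, provided that $t\mapsto Q_t$ is continuously differentiable in the operator norm of $\ell^2$. To see this, apply them to the restrictions to $B(n)$, integrate \eqref{var2} in $t$, and let $n\to\infty$. The restricted kernels $G$ and $-G\dot QG$ are uniformly bounded and converge pointwise. Equilibrium measures are bounded by $Q(0,0)$, and the number of steps of a walk is dominated by a geometric variable. Thus, dominated convergence applies.

\section{Multiplicative inequalities}\label{sm}

In this section $Q^R$ is an admissible family and $r\ge r_0$. We introduce a parameter $L$, always assumed larger than a constant $L_0=L_0(d)$, and we set
\[
\Lambda=\log L,\qquad L'=100L\Lambda .
\]
We write $f\lesssim g$ if $f\le\Lambda^Cg$. Let $D^R(z)$ be the value of $D(0,z)$ for the network $Q^R$, and let
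\[
F(r,R)=\frac1{|B(r)|}\sum_{z\in B(r)}D^R(z).
\]
The function $D^R$ is subadditive. Averaging $D^R(z)\le D^R(y)+D^R(z-y)$ over $y\in B(r/2)$ gives $D^R(z)\le CF(r,R)$ for $|z|\le r/2$. The same bound is obvious for $|z|=1$ when $r<2$. Hence,
\begin{equation}\label{subadd}
D^R(z)\le C(1+|z|/r)F(r,R),\qquad z\in\Z^d .
\end{equation}
If $n\ge100\Lambda R$, then by (c) two walks of $Q^R$ started in $B(n/2)$ remain in $B(n)$, except with probability at most $L^{-10}$. Applying Lemma \ref{dom} to $Q_n$ and the restriction of $Q^R$ to $B(n)$, we infer that
\begin{equation}\label{DnR}
D_n(y,z)\le D^R(y-z)+L^{-10},\qquad y,z\in B(n/2).
\end{equation}

Let now $Mr\le n\le L'r$ and $a,b\in B(r)$, and consider the network $Q_n$. Given disjoint paths $\omega,\omega'$ in $B(r)$ from $a,b$, with endpoints $u,u'$, we put $A=\omega\cup\omega'$ and
\[
m(z)=\sum_{y\notin B(r)}c(u,y)P^{A,B(Mr)}(y,z).
\]
We define $m'$ in the same way from $u'$.

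\begin{lemma}\label{core}
One has $\sum_{\omega,\omega'}\mu_n(A)\,|m|\,|m'|\lesssim D_r(a,b)$.
\end{lemma}

\begin{proof}
Let $y,y'\notin B(r)$. Consider the event that $\gamma_a$ follows $\omega$ and then jumps to $y$, while $\gamma_b$ follows $\omega'$ and then jumps to $y'$. Any forest rooted at $A\cup\{\p\}$ in which $y$ and $y'$ are both joined to $\p$ is completed by these edges to a configuration in this event. Its probability is therefore at least $\mu_n(A)c(u,y)c(u',y')h_A(y)h_A(y')$. These events are disjoint, and on each of them $a$ and $b$ are not joined inside $B(r)$. By Lemma \ref{dom}, their total probability is at most $D_r(a,b)$. It remains to note that $\sum_{y\notin B(r)}c(u,y)h_A(y)=\sum_zm(z)h_A(z)\gtrsim|m|$, by \eqref{escn}.
\end{proof}

\begin{proposition}\label{subm}
For $a,b\in B(r)$ one has $D_{L'r}(a,b)\lesssim\big(F(r,Lr)+L^{-\alpha}\big)D_r(a,b)$.
\end{proposition}

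\begin{proof}
Let $n=L'r$. We cut two disjoint branches at their first exits from $B(r)$. By Lemma \ref{stop} and \eqref{Zb},
\[
D_n(a,b)=\sum_{\omega,\omega'}\mu_n(A)\sum_{y,y'\notin B(r)}c(u,y)c(u',y')Z^A(y,y')
\le\sum_{\omega,\omega'}\mu_n(A)\sum_{z,z'}m(z)m'(z')D_n(z,z').
\]
Let $\rho\ge2Mr$. By (b), from any point of $B(Mr)$ the rate of jumping out of $B(\rho)$ is at most $C(r/\rho)^\alpha$ times the rate of jumping out of $B(Mr)$. Decomposing $m$ according to the last jump, we obtain $m(\{|z|>\rho\})\le C(r/\rho)^\alpha|m|$, and likewise for $m'$. Since $\alpha>1$, it follows from \eqref{subadd} and \eqref{DnR} that the inner sum is at most $C|m||m'|(F(r,Lr)+L^{-\alpha})$. We conclude by Lemma \ref{core}.
\end{proof}

For the opposite inequality we use the quantity
\[
J(r)=\sum\mu_r(\omega\cup\omega'),
\]
where the sum is over all disjoint paths in $B(r)$ that start at $0$ and $\ii$. It is nondecreasing in $r$.

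\begin{proposition}\label{superm}
If $F(r,Lr)\ge L^{-1}$, then $J(L'r)\gtrsim(1-s)^2L^{2\alpha}F(r,Lr)J(r)$.
\end{proposition}

\begin{proof}
Let $R=Lr$, $n=L'r$ and $B=B(2r)$. Let $\varrho$ be the probability measure on $\Z^d$ proportional to $(r+|z|)^{-d-\alpha}$. We first work with $Q^R$, and show that two disjoint branches can be made to avoid $B$ at little cost. For any finite $A$, a last exit decomposition gives
\[
h_A(z)-h_{A\cup B}(z)\le\sum_{v\in B}G(z,v)q_{A\cup B}(v).
\]
By (d), $\sum_z\varrho(z)G(z,v)\le C\Lambda r^{\alpha-d}$. Since $q_{A\cup B}=Q^R(1-h_{A\cup B})$, we obtain from \eqref{cut}
\[
\sum_{v\in B}q_{A\cup B}(v)\le(Q^R\vf_{2r},1-h_{A\cup B})\le C\kappa r^d+Cr^{d-\alpha}\sum_z\varrho(z)h_{A\cup B}(z).
\]
Therefore,
\begin{equation}\label{avoid}
\sum_z\varrho(z)h_A(z)\le C\Lambda\Big(\sum_z\varrho(z)h_{A\cup B}(z)+L^{-\alpha}\Big).
\end{equation}
Choose $z,z'$ independently with law $\varrho$. Their branches are disjoint with probability at least $C^{-1}F(r,R)$. We sample $\gamma_z$ first, and apply \eqref{avoid} with $A=\gamma_z$ to make $\gamma_{z'}$ avoid $B$. We then reverse the order of sampling and apply \eqref{avoid} with $A=\gamma_{z'}$. The probability that the branches are disjoint and both avoid $B$ is thus at least $C^{-1}\Lambda^{-2}F(r,R)-CL^{-\alpha}$. Requiring the two walks to stay in $B(n)$ reduces it by at most $CL^{-\alpha}$. By (a), the weights for the restriction of $Q^R$ to $B(n)$ do not exceed $\mu_n$. Since $F(r,R)\ge L^{-1}$, we conclude that
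\begin{equation}\label{outer}
\kappa^2\sum_{z,z'}\varrho(z)\varrho(z')\sum_{\gamma,\gamma'}\mu_n(\gamma\cup\gamma')\gtrsim F(r,R),
\end{equation}
where $\gamma,\gamma'$ are disjoint paths in $B(n)\setminus B$ starting at $z,z'$.

Now take paths $\omega,\omega'$ as in the definition of $J(r)$, with endpoints $u,u'$, and continue them by jumping to $z,z'$ and following $\gamma,\gamma'$. The four pieces can be recovered from the resulting pair of paths, whose weight is
\[
c(u,z)c(u',z')\mu_n(\gamma\cup\gamma')\mu_n^{\gamma\cup\gamma'}(\omega\cup\omega')
\ge c(u,z)c(u',z')\mu_n(\gamma\cup\gamma')\mu_r(\omega\cup\omega').
\]
By (b), $c(u,z)\ge C^{-1}(1-s)r^{-\alpha}\varrho(z)$. Summing, and using \eqref{outer}, we reach the conclusion.
\end{proof}

\section{Comparison of $(-\Delta)^s$ with $-\Delta$}\label{sf}

In this section we consider the family \eqref{frac}, and write $F_s$ for $F$. Our aim is the following result, in which it is essential that the range of $s$ does not depend on $r$.

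\begin{proposition}\label{window}
There exists $C_*=C_*(d)$ such that, if $L\ge L_0$ and $0\le1-s\le\Lambda^{-C_*}$, then
\[
L^{-\xi}\lesssim F_s(r,Lr)\lesssim L^{-\xi}\qquad\text{for all } r\ge1 .
\]
\end{proposition}

We begin with the case $s=1$.

\begin{lemma}\label{sone}
For $1\le r\le R\le Lr$ one has $F_1(r,R)\lesssim(r/R)^\xi$ and $F_1(r,Lr)\gtrsim L^{-\xi}$.
\end{lemma}

\begin{proof}
The lower bound follows from Proposition \ref{subm} with $(a,b)=(0,\ii)$, and from \eqref{srw}. For the upper bound, let $z\in B(r)$ and $n=100\Lambda R$. By (c) and (a),
\[
D^R(z)\le L^{-10}+R^{-4}\sum_{\gamma,\gamma'}\mu_n(\gamma\cup\gamma'),
\]
where $\gamma,\gamma'$ are disjoint paths in $B(n)$ from $0,z$. The standard Green function bounds for the simple random walk give $g(\rho)\overset{def}{=}\max_y\sum_{v\in B(\rho)}G_n(y,v)\lesssim\rho^2$ for $\rho\ge r$. We classify the pairs by the smallest $\rho=2^kr$, $k\ge0$, such that one of the two paths is contained in $B(2M\rho)$. Those with $k=0$ have total weight at most $2g(2Mr)g(n)\lesssim r^2R^2$. If $k\ge1$, both paths leave $B(M\rho)$. We cut them at their first exits from $B(\rho)$, and drop the requirement that the remaining parts avoid each other. These parts are loop-erasures of walks that leave $B(M\rho)$. With the notation of Lemma \ref{core} at radius $\rho$, the total weight is therefore at most
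\[
2g(2M\rho)g(n)\sum_{\omega,\omega'}\mu_n(A)|m||m'|\lesssim\rho^2R^2D_\rho(0,z)\lesssim\rho^2R^2(r/\rho)^\xi .
\]
Summing over $\rho\le n$ gives $D^R(z)\lesssim(r/R)^\xi$.
\end{proof}

We shall argue by continuity in $s$. Given $R_*\ge1$ and $1\le N\le L^{\xi/4}$, consider the condition
\begin{equation}\label{boot}
F_s(r,R)\le N(r/R)^\xi\qquad\text{whenever }\ 1\le r\le R\le\min\{Lr,R_*\}.
\end{equation}
In the next three lemmas we assume \eqref{boot}, fix $r,R$ in this range, and work with $Q^R$. The constants do not depend on $s$, $N$ or $R_*$. We take $a=0$ and $b\in B(r)$, and denote by $\bar\nu$ the average of $\nu_{0,b}$ over $b$. On $\{0\con b\}$ we let $\sigma$ be the path in the forest from $0$ to $b$.

\begin{lemma}\label{prod}
If $r\le\rho\le R$, then on the event $\{\sigma\subset B(\rho)\}$ one has
\[
\nu\big(w\in B(\rho)\mid\sigma\big)\lesssim N(\rho/R)^\xi .
\]
\end{lemma}

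\begin{proof}
The set $S$ consists of $\sigma$ and a path from $x\in\sigma$ to $\p$. A given $\sigma$ thus has probability $\mu(\sigma)\Cp(\sigma)$. Let $\nn_x$ be the crossing measure of $B(\rho)$, and $m=m^{\sigma,B(M\rho)}$. If $w\in B(\rho)$, the walk from $x$ avoids $S$ from one of the positions $z_k$ onwards. By Lemma \ref{stop}, \eqref{Zb} and the triangle inequality,
\begin{align}\label{pr1}
\nu(\sigma,\,w\in B(\rho))&\le\mu(\sigma)\sum_{x\in\sigma}\sum_{y,z}c(x,y)\nn_x(z)Z^\sigma(y,z)\\
&\le\mu(\sigma)\sum_{x\in\sigma}\sum_{y,z}m(x,y)\nn_x(z)\big(D^R(y)+D^R(z)\big).\notag
\end{align}
By \eqref{cross}, \eqref{exit} and (e), we have $|\nn_x|\lesssim1$ and $\sum_{x,y}m(x,y)\lesssim\Cp(\sigma)$. Put $f=N(\rho/R)^\xi$. By \eqref{subadd} and \eqref{boot}, $D^R\le Cf$ on $B(2M\rho)$. By (a) and (b), we also have for $v\in B(M\rho)$
\[
\kappa+\sum_{z\in\Z^d\setminus B(2M\rho)}c(v,z)D^R(z)\le C\rho^{-\alpha}f .
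\]
We decompose the remaining part of $\nn_x$ and $m$ according to the vertex $v$ from which the last jump is made. By reversibility, the excursions from $\sigma$ spend total time $1-h_\sigma(v)$ at $v\notin\sigma$. Using (d) and \eqref{last}, we obtain
\begin{align*}
\sum_z\nn_x(z)D^R(z)&\lesssim f+f\rho^{-\alpha}\sum_{v\in B(M\rho)}G(x,v)\lesssim f,\\
\sum_{x,y}m(x,y)D^R(y)&\lesssim f\Cp(\sigma)+f\rho^{-\alpha}\sum_{v\in B(M\rho)}(1-h_\sigma(v))\lesssim f\Cp(\sigma).
\end{align*}
Substituting in \eqref{pr1} completes the proof.
\end{proof}

The function $\la$ in Lemma \ref{logG} is large at distances much smaller than $R$. The next lemma shows that such distances rarely occur in \eqref{varf}.

\begin{lemma}\label{short}
For $1\le\delta\le R$ one has
\[
\bar\nu\big(\min\{|x-w|,|w_0|,|w_b-b|\}\le\delta\big)\le L^C(\delta/R)^{\xi/32}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{subm} and \eqref{boot}, $D_{L'\rho}(0,z)\le(L')^{-\xi/2}D_\rho(0,z)$ if $1\le|z|\le\rho\le R_*/L'$. Iterating, we find $D_\rho(0,z)\le(L'|z|/\rho)^{\xi/2}$ for $|z|\le\rho\le R_*$. The walk of $Q^R$ is killed inside $B(\rho)$ with probability at most $C\rho/R$, so Lemma \ref{dom} gives $D^R(z)\le D_\rho(0,z)+C\rho/R$. The choice $\rho=\sqrt{|z|R}$ yields
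\begin{equation}\label{decay}
D^R(z)\le L(|z|/R)^{\xi/4},
\end{equation}
and this is trivial for $|z|>R$.

The reflection $v\mapsto b-v$ exchanges the roles of $0$ and $b$. It thus suffices to consider the events $\{|w_b-b|\le\delta\}$ and $\{w\in\gamma_0,\ |x-w|\le\delta\}$. By \eqref{marg}, (d) and \eqref{cap}, the first has $\bar\nu$-measure at most $Cr^{-d}R^{d-\alpha}\delta^\alpha\log(2+R/\delta)\le CL^d\delta/R$.

For the second we fix $\gamma_0=A$ and $x,w\in A$, and sum over all $b\in\Z^d$ with weight $\kappa$. The path from $b$ to $x$, read backwards, then has the weight of a loop-erased excursion from $x$ to $\p$. Hence,
\begin{equation}\label{T}
\kappa\sum_{b\in\Z^d}\nu_{0,b}(\gamma_0=A,\,x,\,w)=\PP(\gamma_0=A)\,G(x,w)\,T(x,w),
\end{equation}
where $T(x,w)=\sum_{y,z}c(x,y)c(w,z)Z^A(y,z)$. The key point is that $T$ is symmetric. Let $m_{wx}=m^{A,B(x,M\delta)}(w,\cdot)$. For $|x-w|\le\delta$, Lemma \ref{stop} gives
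\[
T(x,w)\le\sum_{y,z}m_{xw}(y)m_{wx}(z)Z^A(y,z).
\]
Put $\rho=2M\sqrt{\delta R}$ and $\ve^2=\max_{|v|\le3\rho}D^R(v)$. By \eqref{decay}, $\ve\le L(\delta/R)^{\xi/16}$. If $y\in B(w,\rho)$ and $z\in B(x,\rho)$, the geometric mean of the two bounds in \eqref{Zb} is at most $\ve(h_A(y)+h_A(z))$. In all cases we thus have
\begin{equation}\label{amgm}
Z^A(y,z)\le h_A(y)\big(\ve+\mathbf 1_{z\notin B(x,\rho)}\big)+h_A(z)\big(\ve+\mathbf 1_{y\notin B(w,\rho)}\big).
\end{equation}
Let $\nn_x$ be the crossing measure of $B(x,\delta)$. In each crossing there is at most one visit to $A$ after which the walk leaves $B(x,M\delta)$ without returning to $A$. Therefore,
\[
\sum_{w\in A\cap B(x,\delta)}G(x,w)m_{wx}(z)\le\nn_x(z).
\]
Using the symmetry in $x,w$ and \eqref{exit}, we conclude that
\[
\sum_{|x-w|\le\delta}G(x,w)T(x,w)\le2\sum_{x\in A}q_A(x)\Big(\ve|\nn_x|+\sum_{z\notin B(x,\rho)}\nn_x(z)\Big).
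\]
The last sum is at most $C(\kappa+\rho^{-\alpha})\sum_{v\in B(x,M\delta)}G(x,v)$. By (d) and \eqref{cross}, the right-hand side is thus bounded by $CL(\delta/R)^{\xi/32}\Cp(A)$. The lemma now follows from \eqref{T} and \eqref{cap}, since $r^{-d}\kappa^{-1}R^{d-\alpha}\le L^d$.
\end{proof}

\begin{lemma}\label{der}
If $R\ge R_0$, then $|\p_sF_s(r,R)|\lesssim N^2(r/R)^\xi$.
\end{lemma}

\begin{proof}
The additive constant in Lemma \ref{logG} cancels in \eqref{varf}, so that
\[
-\p_sF_s(r,R)=\int\Psi\,d\bar\nu,\qquad \Psi=\la(w_0)+\la(w_b-b)-2\la(w-x).
\]
Let $X$ be the largest of $\lo(w_0)$, $\lo(w_b-b)$, $\lo(w-x)$ and $R^{-1}\max_{v\in S}|v|$. Then $|\Psi|\le CX$. By Lemma \ref{short} and (c), $\bar\nu(X>u)\le L^Ce^{-u/C}$. We can thus choose $C_1\ge100$ such that $\{X>C_1\Lambda\}$ contributes at most $L^{-1}\le(r/R)^\xi$ to the integral.

Suppose that $X\le C_1\Lambda$, and let $\rho=2^kr$, $k\ge0$, be minimal with $\sigma\subset B(\rho)$. Then $\rho\le2C_1\Lambda R$, so $\rho$ takes at most $C\Lambda$ values. If $|w|>2\rho$, then $w\notin\sigma$ and $w_0=w_b=w$. The points $w$, $w-b$ and $w-x$ are joined in $B(w,\rho)$ by nearest-neighbour paths of length at most $C\rho$. Lemma \ref{logG} therefore gives, in all cases,
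\[
|\Psi|\lesssim\min\{1,\rho/|w|\}.
\]
By Lemma \ref{prod}, whose conclusion is trivial for radii larger than $R$, the conditional expectation of the right-hand side given $\sigma$ is
\[
\lesssim\sum_{j\ge0}2^{-j}N(2^j\rho/R)^\xi\lesssim N(\rho/R)^\xi .
\]
Here we have used $\xi<1$. It only remains to show that, for $k\ge1$,
\[
\nu(\sigma\not\subset B(\rho/2))\lesssim N(r/\rho)^\xi .
\]
Let $R'=\rho/(2C_1\Lambda)\le R$. If $R'<r$ there is nothing to prove. Otherwise, by \eqref{frac} and \eqref{sub}, Lemma \ref{dom} applies to $Q^R$ and the restriction of $Q^{R'}$ to $B(\rho/2)$. As in \eqref{DnR}, the probability in question is at most $D^{R'}(b)+L^{-10}$, and we conclude by \eqref{subadd} and \eqref{boot}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{window}]
By Lemma \ref{sone} we can choose $N=\Lambda^C\ge R_0$ such that, for $s=1$, \eqref{boot} holds for every $R_*$ with $N/3$ in place of $N$. For $R<R_0$ the inequality in \eqref{boot} is then trivial for all $s$. Fix $R_*$, and let $[s_*,1]\subset[7/8,1]$ be the largest interval containing $1$ on which \eqref{boot} holds. For $s$ in this interval, and $r,R$ as in \eqref{boot} with $R\ge R_0$, Lemma \ref{der} gives
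\begin{equation}\label{close}
|F_s(r,R)-F_1(r,R)|\le(1-s)\Lambda^{C_2}(r/R)^\xi,
\end{equation}
where $C_2\ge1$ depends only on $d$. If $1-s_*<\Lambda^{-C_2}$, then at $s_*$ the inequality in \eqref{boot} holds for $R\ge R_0$ with $2N/3$ in place of $N$. Only finitely many balls $B(r)$ are involved, and $D^R(z)$ is jointly continuous in $(s,R)$. Hence \eqref{boot} would hold in a neighbourhood of $s_*$, a contradiction. Thus \eqref{close} holds whenever $1-s\le\Lambda^{-C_2}$. Since $R_*$ is arbitrary, the proposition follows from Lemma \ref{sone} if $C_*$ is large enough.
\end{proof}

\section{Proof of the main theorem}\label{final}

We fix $7/4\le\alpha=2s<2$ and $p$ satisfying \eqref{hyp}. Constants denoted by $C_p$, and the symbols $o(\cdot)$ and $O(\cdot)$, may depend on $p$. By \eqref{sub}, \eqref{hk} and the local central limit theorem, $|x|^{d+\alpha}c_s(x)$ has a positive limit at infinity. We can therefore run the walk in continuous time, with jump rates $c$ proportional to $p$ and such that $c(x)/c_s(x)\to1$. This does not affect the loop-erasure.

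Let $\vartheta_R=c^R_s/c_s\le1$. For $0\le t\le1$ we consider the walk with rates $(1-t)c_s+tc$, and the network $Q^R_t$ whose conductances and killing rate are
\[
\vartheta_R\big((1-t)c_s+tc\big),\qquad \kappa=R^{-\alpha}+2t\sum_x(1-\vartheta_R(x))|c(x)-c_s(x)| .
\]
Thus $Q^R_0=(R^{-2}-\Delta)^s$. We denote by $G_t$ the Green function of $Q^R_t$. By Proposition \ref{fracadm}, $\sum_x(1-\vartheta_R)c_s\le R^{-\alpha}$. By \eqref{sub}, each fixed term of this sum is $O(R^{-2})$. Consequently, $\p_t\kappa=o(R^{-\alpha})$.

\begin{lemma}\label{gen}
There is a bounded nonincreasing function $\eta$, tending to zero at infinity, such that
\begin{equation}\label{Gdot}
|\p_tG_t(x)|\le\eta(|x|)\br x^{\alpha-d}+o(R^{\alpha-d})\qquad\text{as }R\to\infty,
\end{equation}
uniformly in $x$ and $t$. Moreover, the families $Q^R_t$ are admissible, with $r_0$ independent of $t$.
\end{lemma}

\begin{proof}
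Let $\psi(\zeta)$, $\zeta\in[-\pi,\pi]^d$, be the symbol of $Q^R_t$, and write $\p_t\psi=\p_t\kappa+\chi$. Since $c\ge C_p^{-1}c_s$, we have $\psi\ge C_p^{-1}(R^{-1}+|\zeta|)^\alpha$. The symbol of $\p_tG_t$ is $-(\p_t\kappa+\chi)/\psi^2$. Since $2\alpha>d$, we have $\int\psi^{-2}\le C_pR^{2\alpha-d}$, and the first term contributes $o(R^{\alpha-d})$.

Next, $|\chi(\zeta)|\le\eta_0(|\zeta|)|\zeta|^\alpha$, where $\eta_0$ is bounded, nondecreasing, independent of $R$, and $\eta_0(0^+)=0$. The conductances are at most $C_p|x|^{-d-\alpha}$ and $1<\alpha<2$. Hence both $f=\psi$ and $f=\chi$ satisfy
\[
|\nabla f(\zeta)|\le C_p|\zeta|^{\alpha-1},\qquad |\delta^2_hf(\zeta)|\le C_p|h|^\alpha,
\]
where $\delta^2_hf=f(\cdot+h)-2f+f(\cdot-h)$. By a smooth dyadic partition of unity we write $\chi/\psi^2=\sum_{j\ge0}f_j$, with $f_j$ supported where $|\zeta|\asymp2^{-j}$. The above bounds give
\[
\|f_j\|_1\le C_p\,\eta_0(C2^{-j})\,2^{j(\alpha-d)},\qquad
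\|\delta^2_hf_j\|_1\le C_p\,2^{j(2\alpha-d)}|h|^\alpha\quad\text{if }|h|\le C^{-1}2^{-j}.
\]
For $h=\pi x/|x|^2$, the operator $\delta_h^2$ multiplies the Fourier coefficient at $x$ by $-4$. Given a small $\ve>0$, we use the second estimate when $2^j\le\ve|x|$, and the first one otherwise. The Fourier coefficient of $\chi/\psi^2$ at $x\ne0$ is then at most
\[
C_p|x|^{\alpha-d}\big(\ve^{2\alpha-d}+\ve^{\alpha-d}\eta_0(C/\ve|x|)\big),
\]
and at $x=0$ it is bounded. Since $\ve$ is arbitrary, \eqref{Gdot} follows.

By \eqref{sub} and \eqref{Gdot}, $G_t(x)\le C_p\br x^{\alpha-d}+o(R^{\alpha-d})$. For $R$ large we also have
\begin{equation}\label{Gt}
G_t(x)\ge C_p^{-1}\br x^{\alpha-d},\qquad|x|\le R .
\end{equation}
This follows from \eqref{Glow} and \eqref{Gdot} when $|x|$ is large, and by considering a single jump otherwise.

We now check Definition \ref{adm}. The matrix in (a) is the sum of the corresponding one for $t=0$, of $(\kappa-R^{-\alpha})I$, and of a symmetric matrix of norm at most $\kappa-R^{-\alpha}$. It is therefore positive semidefinite, and its off-diagonal entries are nonnegative because $\vartheta_R\le1$. Property (b) holds for large $r_0$, since $c/c_s\to1$ and $\alpha<2$. By \eqref{cosh}, $\sum_xc_s^R(x)(\cosh(x_i/2R)-1)\le R^{-\alpha}/3$. The same sum for $Q_t^R$ is at most $2R^{-\alpha}/3+O(R^{-2})\le\kappa$, and (c) follows as before. For $r\le R$, \eqref{Gdot} shows that the sum in (d) differs by $o(r^\alpha)$ from its value at $t=0$. For $r>R$ it is at most $\kappa^{-1}\le r^\alpha$.

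For (e) it suffices to verify \eqref{gap}. If $|z|>Mr$ and $r\le R$, then $G_t(z)\le G_0(z)+o(r^{\alpha-d})\le C_pr^{\alpha-d}$. For $|y|\le\sqrt r$ and $r$ large, \eqref{gap} is then a consequence of \eqref{Gt}. For $\sqrt r<|y|\le r$ we have
\[
G_t(y)\ge(1-o(1))G_0(y)\ge(1-o(1))\big(G_0(z)+C^{-1}r^{\alpha-d}\big),
\]
and \eqref{gap} holds for $r$ large with $2C$ in place of $C$.
\end{proof}

\begin{lemma}\label{univ}
Let $F^{(t)}$ be the function $F$ of the family $Q^R_t$. Then, for fixed $L$,
\[
\lim_{r\to\infty}\big(F^{(1)}(r,Lr)-F_s(r,Lr)\big)=0 .
\]
\end{lemma}

\begin{proof}
Let $R=Lr$. All estimates below are uniform in $t$. We first claim that $D^R(y)\to0$ for each fixed $y$. This is a version of Lawler's third moment argument, see \cite[Chap.\ 7]{La2}. Adding a vertex $v$ to a set $A$ increases its capacity by $G^A(v,v)q_{A\cup\{v\}}(v)^2$, and $G^A(v,v)\ge C_p^{-1}$. The probability that $\gamma_0$ begins with a path $\omega$ ending at $v$ is $\mu(\omega)q_\omega(v)$. Reversing and translating $\omega$, we obtain
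\[
C_p\,\EE\Cp(\gamma_0)\ge\sum_\omega\mu(\omega)q_\omega(v)^3=\kappa^{-1}\,\EE\big[q_{\gamma_0}(0)^3\big].
\]
By \eqref{cap} and Jensen's inequality, $\EE q_{\gamma_0}(0)\le C_pR^{(d-2\alpha)/3}\to0$. The left-hand side is at least $D^R(y)$ times the conductance between $0$ and $y$, which is bounded below. This proves the claim.

Next, fix $\delta\ge1$ and $\rho\ge\delta$. Inserting \eqref{amgm} directly in the definition of $T$, we find for $|x-w|\le\delta$
\[
T(x,w)\le C_p\big(q_A(x)+q_A(w)\big)\Big(\max_{|v|\le3\rho}D^R(v)^{1/2}+\kappa+\rho^{-\alpha}\Big).
\]
We use \eqref{T} and \eqref{cap}, and let first $r\to\infty$ and then $\rho\to\infty$. It follows that $\bar\nu(|x-w|\le\delta)\to0$.

Finally, we average \eqref{var2} over $b\in B(r)$, with $a=0$. By \eqref{Gdot} and \eqref{cap}, the first expectation contributes $r^{-d}R^{d-\alpha}o(r^\alpha)=o(1)$. For the same reasons, the terms with $|x-v|>R$ in the second expectation contribute $o(1)$. In the remaining terms $|\p_tG_t|\le C_p(\eta(|x-v|)+o(1))G_t$, by \eqref{Gt}. Therefore,
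\[
|\p_tF^{(t)}(r,R)|\le C_p\,\bar\nu(|x-w|\le\delta)+C_p\,\eta(\delta)+o(1).
\]
We integrate in $t$, and let $r\to\infty$ and then $\delta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $0\le\beta^\pm(p)\le d$, we may assume that $2-\alpha$ is smaller than a constant depending only on $d$. We choose $L$ by the condition $1-s=\Lambda^{-C_*}$, so that $1-s\gtrsim1$. By Proposition \ref{window} and Lemma \ref{univ}, $L^{-\xi}\lesssim F^{(1)}(r,Lr)\lesssim L^{-\xi}$ for all large $r$. For such $r$, and $|z|\le r$, Propositions \ref{subm} and \ref{superm} give
\[
D_{L'r}(0,z)\le(L')^{-\xi+\ve}D_r(0,z),\qquad J(L'r)\ge(L')^{2\alpha-\xi-\ve}J(r),
\]
where $\ve=C\Lambda^{-1}\log\Lambda\le C(2-\alpha)^{1/(2C_*)}$. We may assume $\ve<\xi$. By iteration and monotonicity,
\begin{equation}\label{two}
D_n(0,z)\le C_p(|z|/n)^{\xi-\ve},\qquad J(n)\ge C_p^{-1}n^{2\alpha-\xi-\ve},\qquad n\ge1,\ z\in\Z^d .
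\end{equation}
It remains to pass from \eqref{two} to $\EE M_n=\sum_{x\in B(n)}\PP(x\in\gamma_0)$, computed in the network $Q_n$. We note that its killing rates are at least $C_p^{-1}n^{-\alpha}$, and its conductances are at least $C_p^{-1}n^{-d-\alpha}$.

For the lower bound let $r=n/10$ and $n/4\le|x|\le n/2$. Take a path $\omega_0$ in $B(r)$ starting at $0$, and disjoint paths $\omega,\omega'$ in $B(x,r)$ starting at $x$ and $x+\ii$. Consider the path formed by $\omega_0$, the reversal of $\omega$, and $\omega'$, in this order. It determines its three pieces, and it coincides with $\gamma_0$ with probability at least $C_p^{-1}n^{-d-2\alpha}\mu_r(\omega_0)\mu_r((\omega\cup\omega')-x)$. The sum of $\mu_r(\omega_0)$ is the mean exit time from $B(r)$, which is at least $C^{-1}r^\alpha$ by \eqref{cut} and Dynkin's formula. Hence $\PP(x\in\gamma_0)\ge C_p^{-1}n^{-d-\alpha}J(r)$, and by \eqref{two},
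\begin{equation}\label{low}
\EE M_n\ge C_p^{-1}n^{\alpha-\xi-\ve}.
\end{equation}

For the upper bound fix $0\ne x\in B(n)$, and let $f(a)=\PP(x\in\gamma_a)=\EE H_{\gamma_x}(a,x)$. By \eqref{last}, Lemma \ref{dom} applied to $B(x,n-|x|)$, and \eqref{two},
\[
\sum_a\kappa(a)f(a)=\EE q_{\gamma_x}(x)=\sum_{z}c(z)D_n(x,x+z)\le C_p(1+n-|x|)^{-\xi+\ve}.
\]
The function $f$ is subharmonic away from $x$. We stop the walk from $0$ at its first jump longer than $\rho=|x|^{1-\ve}$. The position after that jump has a distribution bounded by $C_p\rho^{-d}$. For $C_p$ large, the functions $\cosh(y_i/C_p\rho)$ are superharmonic for the walk killed at that jump. The probability of reaching $x$ earlier is thus at most $2\exp(-|x|^\ve/C_p)$. Consequently,
\[
f(0)\le2e^{-|x|^\ve/C_p}+C_p\rho^{-d}\sum_af(a)\le2e^{-|x|^\ve/C_p}+C_pn^\alpha|x|^{-d+d\ve}(1+n-|x|)^{-\xi+\ve}.
\]
Summing over $x$, and using $\xi<1$, we obtain
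\begin{equation}\label{up}
\EE M_n\le C_pn^{\alpha-\xi+(d+1)\ve}.
\end{equation}
Since $\alpha-\xi=\beta_d-(2-\alpha)$, the theorem follows from \eqref{low} and \eqref{up}.
\end{proof}

\end{document}
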